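\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\def\bbH{\mathbb H}\def\bbR{\mathbb R}\def\bbV{\mathbb V}\def\bbZ{\mathbb Z}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cR{\mathcal R}\def\cT{\mathcal T}
\def\cX{\mathcal X}
\def\lc{\lesssim}\def\gc{\gtrsim}\def\lk{\lessapprox}\def\gk{\gtrapprox}
\def\eps{\varepsilon}\def\ka{\kappa}\def\la{\lambda}\def\ga{\gamma}\def\Ga{\Gamma}
\def\vphi{\varphi}\def\vs{\varsigma}\def\one{\mathbf 1}
\def\supp{\operatorname{supp}}

\begin{document}
\title[Circular means on the Heisenberg group]
{Circular means on the Heisenberg group:\\ The maximal theorem and its stability}
\author{Claude}
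\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B25, 22E25, 43A80, 35S30}

\begin{abstract}
We prove that the circular maximal operator on the Heisenberg group $\bbH^1$ is bounded on $L^p$ in the optimal range $p>2$. The same holds for every closed real analytic curve with nonvanishing curvature in every nonvertical plane, and for every smooth curve with nonvanishing curvature that has finite order of contact with certain hyperbolas. In contrast with $\bbH^n$, $n\ge2$, curvature alone does not suffice: there are smooth convex curves with nonvanishing curvature whose maximal operator is unbounded for all $p<\infty$.
\end{abstract}
\maketitle

\section{Introduction}

We write the multiplication in $\bbH^1=\bbR^2\times\bbR$ as
$$(x,u)\cdot(y,v)=(x+y,\,u+v+x^\intercal Jy),$$
where $J\neq0$ is skew symmetric. Given a linear functional $\la$ on $\bbR^2$, let $\Sigma$ be a smooth curve with nonvanishing curvature in the plane $\bbV_\la=\{(y,\la(y))\}$. Let $\mu=\chi\,d\sigma$, with $d\sigma$ arclength and $\chi\in C^\infty_c(\Sigma)$. Denote by $\mu_t$ the image of $\mu$ under the automorphism $(x,u)\mapsto(tx,t^2u)$. We study the maximal function
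$$Mf=\sup_{t>0}|f*\mu_t|.$$

The analogous operator on $\bbH^n$, $n\ge2$, was introduced by Nevo and Thangavelu \cite{NeTh}. For $\la=0$ the optimal range $p>\frac{2n}{2n-1}$ was found by M\"uller and Seeger \cite{MuSe} and by Narayanan and Thangavelu \cite{NaTh}. Anderson, Cladek, Pramanik and Seeger \cite{ACPS} showed that this range persists for every $\la$ and every convex hypersurface with nonvanishing curvature surrounding the origin. For other two step groups see \cite{RSS,RySe,RySe2,Ryu}.

For $n=1$, Bourgain's circular maximal theorem \cite{Bo} suggests the range $p>2$. For the circle and $\la=0$, Beltran, Guo, Hickman and Seeger \cite{BGHS} proved this for functions of the form $f(|x|,u)$; see also Lee and Lee \cite{LL}. For general functions the problem has remained open, even in that case (cf.\ \cite{Kim,Ryu}). Here we solve it, and we determine how far the theorem of \cite{ACPS} extends to $n=1$.

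Identify $\bbV_\la$ with $\bbR^2$. The \emph{pole} of $\bbV_\la$ is the point $P$ for which $\la(y)=y^\intercal JP$. We call a hyperbola in $\bbV_\la$ \emph{critical} if one of its asymptotes passes through $P$.

\begin{thm}\label{main}
Suppose that at no point of $\supp\mu$ does $\Sigma$ have contact of infinite order with a critical hyperbola. Then $M$ extends to a bounded operator on $L^p(\bbH^1)$ for $p>2$. In particular this holds, for every $\la$, if $\Sigma$ is a circle or any other closed real analytic curve with nonvanishing curvature.
\end{thm}

The range is optimal for every nonzero $\mu\ge0$. Indeed, Stein's planar example for $p\le2$ can be multiplied by a cutoff function in $u$.

The hyperbolas are a real obstruction. Call a critical hyperbola \emph{exceptional} if it passes through the origin and its tangent line there contains $P$. For $\la=0$ there are none of these.

\begin{thm}\label{hyp}
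Let $\cH$ be a critical hyperbola.

(i) Suppose that $\cH$ is not exceptional, that $\chi\ge0$, and that $\chi>0$ on an arc common to $\Sigma$ and $\cH$. Then $M$ is unbounded on $L^p(\bbH^1)$ for every $p<\infty$.

(ii) If $\cH$ is exceptional and $\Sigma\subset\cH$, then $M$ is bounded on $L^p(\bbH^1)$ for $p>2$.
\end{thm}

{\it Remark.} For $\mu\ge0$ the two theorems determine the range of $p$ for every real analytic arc with nonvanishing curvature and every $\la$. They leave open the case of smooth curves that touch a critical hyperbola to infinite order but are not covered by Theorem \ref{hyp}.

For $\la=0$ the estimate for the unit circle survives all smooth perturbations that are small in $C^3$ (see \S\ref{generalsect}). It does not survive all those that are small in $C^2$, since one can splice in a short arc of an osculating critical hyperbola. Thus the theorem of \cite{ACPS} would be false for $n=1$ without an additional hypothesis.

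\medskip

{\it This paper.} In \S\ref{outline} we formulate an $L^4$ local smoothing estimate and deduce a bound for dilations in $[1,2]$. The tools are collected in \S\ref{background}. In \S\ref{decsect} we prove a decoupling inequality for the X-ray transform. It is applied in \S\ref{nondegsect} under a nondegeneracy condition, which is removed in \S\ref{generalsect}. Theorem \ref{main} is deduced in \S\ref{globalsect}, and Theorem \ref{hyp} in \S\ref{hypsect}. The $L^2$ estimates are in the appendix.

\section{Main estimates}\label{outline}

Write $x\wedge y=x_1y_2-x_2y_1$ and
$$\cE(f)=\|f\|_\infty^2\|f\|_2^2,$$
so that $\|f\|_4^4\le\cE(f)$. Fix $\vphi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and $\vphi\in C^\infty_c(-1,1)$ with $\sum_{n\in\bbZ}\vphi(\cdot-n)=1$.

By linear changes of variables and a partition of unity we may assume that $x^\intercal Jy=\frac12x\wedge y$ and that $P-\Sigma$ is a graph $\Ga(\theta)=(\theta,\ga(\theta))$. Here $\ga''\ne0$ on a compact interval $\Theta$, and $\mu=\chi(\theta)d\theta$ with $\chi$ supported in the interior of $\Theta$.

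We replace $u$ by the coordinate $x_3=\frac12x_1x_2-u$. The group law becomes $x\cdot y=x+y+(0,0,x_2y_1)$, and the vector fields $X_1=\partial_1+x_2\partial_3$ and $X_2=\partial_2$ are left invariant. Put $X_P=P_1X_1+P_2X_2$. In the original coordinates we have $(y,\la(y))=(y-P,0)\cdot(P,0)$. Therefore
\begin{equation}\label{conv}
f*\mu_t(x)=\cA f(x\cdot\exp(-tX_P),t),\qquad \cA f(w)=\int f(s,Y(s,w))\,\frac{\chi(\theta)}t\,ds,
\end{equation}
where $w=(x,t)\in\bbR^4$, $\theta=(s-x_1)/t$, and
$$Y(s,w)=\big(x_2+t\ga(\theta),\ x_3+x_2(s-x_1)+\tfrac12t^2\theta\ga(\theta)\big).$$
Differentiating $f*\mu_t$ in $t$ amounts to applying $\cD=\partial_t-X_P$ to $\cA f$.

From now on $f$ is a function of $(s,y)\in\bbR\times\bbR^2$, and $\widehat f(s,\xi)$ is its Fourier transform in $y$. Set
$$D=\ga-\theta\ga',\qquad \vs=\xi_1+\tfrac12t\theta\xi_2 .$$
A calculation gives
\begin{equation}\label{freq}
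(\xi\cdot X_2Y,\,-\xi\cdot X_1Y)=\vs\Ga'+\tfrac12t\xi_2\Ga,\qquad \xi\cdot\partial_3Y=\xi_2,\qquad \xi\cdot\partial_tY=\vs D.
\end{equation}
Since $D'=-\theta\ga''$, the zeros of $D$ are simple, except for a double zero at $\theta=0$ when $\ga(0)=0$.

A \emph{symbol} is a smooth function $m(\theta,t,\xi)$ supported where $\theta\in\Theta$, $\frac12\le t\le3$ and $\frac12\le|\xi|\le2$. For $k\ge1$ define
\begin{align*}
A_k[m]f(w)&=(2\pi)^{-2}\iint e^{i\xi\cdot Y(s,w)}m(\theta,t,2^{-k}\xi)\widehat f(s,\xi)\,d\xi\,ds,\\
M_k[m]f(x)&=\sup_{1\le t\le2}|A_k[m]f(x\cdot\exp(-tX_P),t)|.
\end{align*}
Norms of these functions are always taken over a fixed bounded set. For $0<\ka\le\frac12$ we say that $m$ is of \emph{class $\ka$} if $|D|\ge\ka$ on its support and $|\partial^\alpha m|\le C_\alpha\ka^{-|\alpha|}$ for all $\alpha$. We write $A\lk B$ for $A\le C\ka^{-C}B$.

The main estimate is the following.

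\begin{proposition}\label{L4}
Under the hypothesis of Theorem \ref{main} there is $c>0$ such that
\begin{equation}\label{L4eq}
\|A_k[m]f\|_4^4\lk 2^{-k(1+c)}\cE(f)
\end{equation}
for all $m$ of class $\ka$ which vanish for $\theta\notin\supp\chi$.
\end{proposition}

We combine it with an $L^2$ bound in which $D$ is allowed to vanish.

\begin{proposition}\label{L2}
For every fixed symbol $m$ we have $\|M_k[m]f\|_2\lc k\|f\|_2$.
\end{proposition}

\begin{corollary}\label{cor}
Assume the hypothesis of Theorem \ref{main}. Let $m$ be a fixed symbol vanishing for $\theta\notin\supp\chi$, and let $2<p<\infty$. Then $\|M_k[m]f\|_p\lc2^{-kc(p)}\|f\|_p$ with $c(p)>0$.
\end{corollary}

\begin{proof}
The fundamental theorem of calculus gives
\begin{equation}\label{sob}
\|M_k[m]f\|_p^p\lc\|A_k[m]f\|_p^{p-1}\big(\|A_k[m]f\|_p+\|\cD A_k[m]f\|_p\big).
\end{equation}
Here $\cD A_k[m]=A_k[i2^k(\xi\cdot\cD Y)m+\cD m]$, and by \eqref{freq} the bracket is again a function of $(\theta,t,\xi)$.

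Let $\ka=2^{-\eta k}$ with $\eta>0$ small. Write $m=m'+m''$, where $m'=m\vphi_0(D/\ka)$. The operator $M_k[m']$ has norm $O(\ka^{1/2})$ on $L^\infty$, and trivially norm $O(2^{2k})$ on $L^2$. So its norm on $L^{p_0}$ decays exponentially in $k$ if $p_0>4$ is large.

By \eqref{sob} and Proposition \ref{L4}, $\|M_k[m'']f\|_4^4\lc2^{-ck/2}\cE(f)$. For characteristic functions this is a restricted type $(4,4)$ inequality. Interpolation with the uniform $L^\infty$ bound gives exponential decay on $L^{p_0}$.

Hence $M_k[m]$ decays exponentially on $L^{p_0}$. Now interpolate with Proposition \ref{L2} and with the $L^\infty$ bound.
\end{proof}

We shall first prove \eqref{L4eq} under a nondegeneracy condition. Put $a=Y$ and $b=\partial_sY$. Then
$$b_1=\ga'(\theta),\qquad q:=b_2-a_1=-tD/2.$$
For fixed $s$ the map $w\mapsto(a,b)$ has Jacobian comparable to $|D|$. Where $D\neq0$ the curves satisfy
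\begin{equation}\label{ode}
\partial_s^2Y=2G(a,b):=\big(-V(b_1)/q,\ b_1+U(b_1)\big),
\end{equation}
where $U(\ga')=\theta\ga''/2$ and $V(\ga')=D\ga''/2$. Define
\begin{equation}\label{Cdef}
\begin{aligned}
\cC&=2q^4(\xi_2\partial_{b_1}-\xi_1\partial_{b_2})^3(\xi\cdot G)\\
&=U'''(q\xi_2)^4-V'''(q\xi_2)^3\xi_1-3V''(q\xi_2)^2\xi_1^2-6V'q\xi_2\,\xi_1^3-6V\xi_1^4,
\end{aligned}
\end{equation}
with $U$, $V$ and their derivatives evaluated at $b_1$. Let
\begin{equation}\label{Edef}
E=(\xi_1,\ \ga'\xi_1+q\xi_2)=\vs\Ga'-\tfrac12t\xi_2\Ga .
\end{equation}
Since $q\xi_2=\Ga'\wedge E$, we see that $\cC=\cC(\theta,E)$ is a quartic form in $E$ whose coefficients are smooth functions of $\theta$ alone.

\begin{proposition}\label{nondeg}
There is an absolute constant $c>0$ such that \eqref{L4eq} holds whenever $m$ is of class $\ka$ and $|\cC|\ge\ka$ on $\supp m$.
\end{proposition}

{\it Remark.} For the unit circle and $\la=0$ we have $\ga=\sqrt{1-\theta^2}$, $D=1/\ga$ and $\cC=3|E|^4$. In this case Proposition \ref{nondeg} already contains Proposition \ref{L4}.

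\section{Background and idea of the proof}\label{background}

As in the work of Mockenhaupt, Seeger and Sogge \cite{MSS}, any local smoothing gain suffices. The $L^2$ and $L^\infty$ bounds give \eqref{L4eq} with $c=0$. For the family of all lines in $\bbR^3$ nothing better is true, because $f$ may be concentrated near a plane. The decoupling step shows that planes are the only obstruction for lines.

Short arcs of our curves with nearby directions can be straightened by a quadratic shear. A function for which there is no gain must therefore be concentrated on patches of quadric surfaces. When $\cC\neq0$, the Hessian of these surfaces changes with the direction of the arcs. A planar estimate then shows that no function is adapted to all of these Hessians.

The use of quadratic shears together with decoupling follows \cite{ACPS}. The quartic $\cC$ is a form of a classical invariant of second order systems \cite{Fe}. The geometry of such systems was applied to curved Kakeya problems in \cite{GGNSZ}.

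We use three tools.

\subsection*{\it Cone decoupling}
Let $I$ run over the intervals of length $\delta$ in a partition of a bounded interval. Let $v_I$ be functions on $\bbR^3$ with Fourier support within $O(\delta^2)$ of $\{\rho(1,s,s^2):s\in I,\ |\rho|\approx1\}$. Bourgain and Demeter \cite{BD} proved that $\|\sum v_I\|_4\lc_\eps\delta^{-\eps}(\sum\|v_I\|_4^2)^{1/2}$. Hence
\begin{equation}\label{cone}
\Big\|\sum_Iv_I\Big\|_4^4\lc\delta^{-4/3}\sum_I\|v_I\|_4^4\le\delta^{-4/3}\max_I\|v_I\|_\infty^2\sum_I\|v_I\|_2^2 .
\end{equation}
By Fubini's theorem the $v_I$ may depend on a fourth variable.

The inequality extends to cones $\{\rho(Z(s),1)\}$ over plane curves with $Z'\wedge Z''\ne0$; see \cite{PrSe,BD}. Suppose that $|\rho|^{\pm1}$, $|Z'\wedge Z''|^{-1}$, finitely many derivatives of $Z$, and the constant in $O(\delta^2)$ are at most $\Lambda$. Then the constant in \eqref{cone} is $O(\Lambda^C)$. To see this, decompose dyadically in $\rho$, cut the curve into polynomially many arcs, and normalize each arc by a linear map.

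\subsection*{\it Multilinear restriction}
Let $S_1,\dots,S_4$ be pieces of a fixed compact smooth hypersurface in $\bbR^4$, such that any choice of unit normals, one to each piece, has determinant at least $\nu$ in modulus. Let $v_i$ have Fourier support within $O(1/R)$ of $S_i$. Bennett, Carbery and Tao \cite[Theorem 1.16, Lemma 2.2]{BCT} proved that, for cubes $B$ of side $R$,
\begin{equation}\label{bct}
\int_B\prod_{i=1}^4|v_i|^{2/3}\lc_\eps\nu^{-C}R^{\eps-4/3}\prod_{i=1}^4\|v_i\|_2^{2/3}.
\end{equation}
The polynomial dependence on $\nu$ follows from the case $\nu\approx1$. One cuts the $S_i$ into pieces of diameter $\nu^{C'}$, maps the four normals linearly to the coordinate vectors, and dilates.

\subsection*{\it Localization of frequencies}
An error is \emph{negligible} if its $L^4$ norm is $\lk2^{-kN}\|f\|_4$, with $N$ as large as we please. Suppose that
\begin{equation}\label{mild}
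|\partial^\alpha m|\le C_\alpha2^{k|\alpha|/100}\quad\text{for all }\alpha .
\end{equation}
Let $Q\subset\bbR^4$ be a cube of side $\rho\ge2^{-4k/9}$, let $\chi_Q$ be a bump function adapted to $2Q$, and let $f$ be supported in $\{s\in I\}$. Integration by parts in $w$ shows that, up to a negligible error, $\chi_QA_k[m]f$ has Fourier support within $O(2^k\rho)$ of
\begin{equation}\label{loc}
\{2^k\nabla_w(\xi\cdot Y)(s,w):\ s\in I,\ w\in2Q,\ (\theta,t,\xi)\in\supp m\}.
\end{equation}

\section{The decoupling step}\label{decsect}

For $a,b\in\bbR^2$ let
$$\cX f(a,b)=\cX_bf(a)=\int f(s,a+sb)\,ds.$$
Call $f\in L^2\cap L^\infty$ \emph{admissible} if $\widehat f(s,\xi)$ is supported where $|s|\le1$ and $\frac12\le\xi_2\le2$. The Fourier transform of $\cX_bf$ is $\int e^{is\xi\cdot b}\widehat f(s,\xi)\,ds$. Plancherel's theorem in $(a,b_2)$ and interpolation with $L^\infty$ give, for admissible $f$,
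\begin{equation}\label{fixed}
\sup_{b_1}\int_\bbR\|\cX_bf\|_p^p\,db_2\lc\|f\|_p^p,\qquad p=2,4.
\end{equation}

Fix $\beta\in C^\infty_c(0,\infty)$ equal to $1$ on $[\frac12,2]$. For $\sigma>0$ and $\nu\in\bbR$, let $\Delta_{\sigma,\nu}$ be the operator in $y$ with multiplier $\vphi(\frac{\xi_1}{\sigma\xi_2}-\nu)\beta(\xi_2)$. These operators have uniformly integrable kernels and commute with $\cX_b$. Moreover $\sum_{n\in\bbZ}\cE(\Delta_{\sigma,n}f)\lc\cE(f)$.

\begin{proposition}\label{dec}
There is an absolute constant $C_0\ge2$ with the following property. Let $K\ge2$ and $j\ge1$ be integers, and let $R,\sigma>0$ satisfy $R\sigma\ge K^{C_0}$. Let $f$ be admissible, with $|\xi_1|\le K^j\sigma\xi_2$ on $\supp\widehat f$. Let $\cT$ be an interval of length $R$, and let $\Omega\subset\cT\times\bbR$ be measurable. Then
\begin{equation}\label{deceq}
\int_\Omega\|\cX_bf\|_4^4\,db\lc_j\sum_{n\in\bbZ}\int_\Omega\|\cX_b\Delta_{\sigma,n}f\|_4^4\,db+K^{-1}R\,\cE(f).
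\end{equation}
\end{proposition}

The point is that the first term on the right carries no power of $K$. The proof uses the method of Bourgain and Guth \cite{BG} on a doubly ruled cone. For the role of the rulings in related problems see \cite{HI,DW}.

\begin{proof}
The assertion is invariant under dilations of $y_1$. The shears $y_2\mapsto y_2+n\sigma y_1$, $n\in\bbZ$, preserve the strip $\cT\times\bbR$ and relabel the operators $\Delta_{\sigma,n}$. So the case $j$ follows by applying the case $j-1$ with $K\sigma$ in place of $\sigma$, and then the case $j=1$ to each $\Delta_{K\sigma,n}f$. The factors $\Delta_{K\sigma,n}$ can then be dropped, because they are bounded on $L^4$ and only $O(1)$ of them interact with a given $\Delta_{\sigma,n'}$.

We may thus assume that $j=1$, $\sigma=1/K$ and $\|f\|_\infty=1$. Let $L=K^{C_1}$, where $C_1$ is a large even integer; $C_0$ will be much larger. A \emph{cap} is a triple $\tau=(I,n',n)$, where $I$ is an interval of the grid of mesh $1/L$, for which
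$$f_\tau=\one_I(s)\Delta_{1/L,n'}\Delta_{1/K,n}f$$
is not zero. There are $O(L^2)$ caps. The functions $u_\tau=\cX f_\tau$ add up to $\cX f$, and $|u_\tau|\lc1/L$. The frequencies of $u_\tau$ have the form
$$(\xi,s\xi)=\xi_2(\phi,1,s\phi,s),$$
with $(s,\phi)$ in a square of side $O(1/L)$. These squares have bounded overlap. Up to a signed permutation of coordinates, the normal to this cone is $\mathbf n(s,\phi)=(\phi,1,s\phi,s)$.

Cover the slab $\{b_1\in\cT\}\subset\bbR^4$ by a grid of cubes $Q$ of side $L$. Let $\eta_Q$ be a Schwartz function adapted to $Q$, with $|\eta_Q|\ge1$ on $Q$ and with Fourier support in the ball of radius $1/L$ about the origin. By \eqref{fixed},
\begin{equation}\label{mass}
\sum_Q\sum_\tau\|\eta_Qu_\tau\|_2^2\lc R\|f\|_2^2 .
\end{equation}
Call $\tau$ \emph{large} for $Q$ if $\sup_Q|u_\tau|\ge L^{-4}$, and \emph{small} otherwise. On $Q$ we have
$$\Big(\sum_{\tau\text{ small}}|u_\tau|\Big)^4\lc L^{-2}\sum_\tau|u_\tau|^2 .$$
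By \eqref{mass} the small caps are accounted for by the last term of \eqref{deceq}.

Choose four large caps for which the vectors $\mathbf n$ at the centers span the greatest volume. Call $Q$ \emph{broad} if the least singular value of the matrix of these four vectors is at least $C/L$, with $C$ large. Then the four caps satisfy the hypothesis of \eqref{bct} with $\nu\gc L^{-4}$.

If the greatest volume is positive, Cramer's rule expresses the vector of any large cap through these four, with coefficients of modulus at most $1$. If it is zero, or if there are fewer than four large caps, all the vectors lie in a hyperplane. Hence, when $Q$ is not broad, there is a $2\times2$ matrix $\Lambda$ of norm $1$ with
\begin{equation}\label{narrow}
|(1,s)\Lambda(\phi,1)^\intercal|\lc1/L\quad\text{on all large caps.}
\end{equation}

\smallskip
{\it Broad cubes.} For every cube $B$ of side $R$ we have $\|\eta_Bu_\tau\|_2^2\lc R^3$, where $\eta_B$ is defined like $\eta_Q$. Indeed, the lines with parameters in $B$ see only a part of $\{|s|\le1\}$ of measure $O(R^2)$. We restrict $f_\tau$ to the $R$-neighborhood of this set, restore the frequency cutoff $\beta$, and use \eqref{fixed}. All tails decay rapidly.

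Let $\tau_1,\dots,\tau_4$ be transversal as above, and let $h_i\in\bbR^4$. Apply \eqref{bct}, with $\eps=1/12$, to $v_i=\eta_Bu_{\tau_i}(\cdot+h_i)$. The right side is at most $L^CR^{-1/4}\sum_i\|v_i\|_2^2$. We sum over a grid of cubes $B$ covering $\bigcup Q$, using \eqref{fixed} and $|u_\tau|\lc1$. This gives
$$\int_{\bigcup Q}\prod_{i=1}^4|u_{\tau_i}(z+h_i)|\,dz\lc L^CR^{3/4}\|f\|_2^2,$$
uniformly in the $h_i$. Since $u_\tau$ has bounded frequencies,
$$\sup_Q|u_\tau|\lc L^5\int|u_\tau(z+h)|(1+|h|)^{-5}dh\quad\text{for all }z\in Q.$$
Therefore the number of broad cubes is $O(L^CR^{3/4}\|f\|_2^2)$, with a larger $C$. As $|\cX f|\lc1$, they contribute $O(K^{-1}R\|f\|_2^2)$ once $C_0$ is large in terms of $C_1$.

\smallskip
{\it Cubes with $|\det\Lambda|\ge K^{-2}$.} Put $\rho=(\Lambda\xi)_2$. On large caps \eqref{narrow} gives $(\Lambda\xi)_1=-s\rho+O(1/L)$, and hence $K^{-2}\lc|\rho|\lc1$. The linear surjection
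$$(\xi,\xi')\mapsto\big((\Lambda\xi)_2,\,(\Lambda\xi')_2,\,-(\Lambda\xi')_1\big)$$
sends $(\xi,s\xi)$ to $\rho(1,s,s^2)+O(1/L)$. Also, since $|(1,s)\Lambda|\gc K^{-2}$, each $I$ belongs to only $O(K^2)$ large caps.

Group the large caps according to intervals in $s$ of length $\delta=L^{-1/2}$. The sum of the $u_\tau$ in a group is $O(K^2\delta)$. By \eqref{cone} and the almost orthogonality of the functions $\eta_Qu_\tau$,
$$\int_Q\Big|\sum_{\tau\text{ large}}u_\tau\Big|^4\lc K^C\delta^{2/3}\sum_\tau\|\eta_Qu_\tau\|_2^2 .$$
Here $C$ does not depend on $C_1$. We fix $C_1$ so that $K^C\delta^{2/3}\le1/K$, and use \eqref{mass}.

\smallskip
{\it Cubes with $|\det\Lambda|<K^{-2}$.} Now $\Lambda$ is within $K^{-2}$ of a matrix of rank one and norm one. By \eqref{narrow} there are two intervals of length $O(1/K)$ such that, on each large cap, $s$ lies in the first or $\phi$ lies in the second. Let $I^*$ run over the grid of mesh $1/K$. Inclusion and exclusion gives, on $Q$,
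\begin{multline*}
|\cX f|\lc\max_n|\cX\Delta_{\sigma,n}f|+\max_{I^*}|\cX(\one_{I^*}f)|\\
+\max_{I^*,n}|\cX(\one_{I^*}\Delta_{\sigma,n}f)|+\sum_{\tau\text{ small}}|u_\tau| .
\end{multline*}
The first term produces the sum in \eqref{deceq}. The functions in the next two terms are $O(1/K)$. By \eqref{fixed}, the integrals of their squares over the slab add up to $O(R\|f\|_2^2)$. So these terms contribute $O(K^{-2}R\|f\|_2^2)$.
\end{proof}

\section{Proof of Proposition \ref{nondeg}}\label{nondegsect}

Throughout this section
$$H=2^{k/9},\qquad K=\lfloor H^{1/(20C_0)}\rfloor .$$
We shall gain a factor $1/K$. We may assume that $K$ exceeds any fixed power of $1/\ka$, since otherwise the estimates are trivial.

\subsection{\it A model case}
We begin with a planar estimate.

\begin{lemma}\label{planar}
Let $F$ be a function on $\bbR^2$ with Fourier support in $\{\frac12\le\xi_2\le2\}$, and put $F^h(y)=F(y_1,y_2+hy_1^2)$. If $\sigma^2\le H$, then for all $h_0$
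$$\frac1H\int_{h_0}^{h_0+H}\int_\bbR\|\Delta_{\sigma,\nu}F^h\|_4^4\,d\nu\,dh\lc(\sigma^2/H)^{1/3}\cE(F).$$
\end{lemma}

\begin{proof}
The value of $H$ plays no role here. A dilation of $y_1$ reduces matters to $\sigma=1$ and $H\ge1$. There is a Schwartz function $\psi$ with
$$\Delta_{1,\nu}F^h(y)=\iint\psi(s,z)F\big(y_1+s,\ y_2-z-\nu s+h(y_1+s)^2\big)\,ds\,dz .$$
Split the $s$-integral into unit intervals, and use Minkowski's inequality in this sum and in $z$. For fixed $y_1$ and $h$, make an affine change of the variables $(y_2,\nu)$ with Jacobian of modulus $1$. By the decay of $\psi$ it then suffices to show that
$$v(\alpha,\nu,h)=\int_0^1g(s,\alpha+\nu s+hs^2)\,ds$$
satisfies $\int_{h_0}^{h_0+H}\iint|v|^4\lc H^{2/3}\cE(g)$, whenever $g$ has frequencies in $[\frac12,2]$ in its second variable.

Multiply $v$ by a Schwartz function of $h$ adapted to $[h_0,h_0+H]$, with Fourier support in $[-1/H,1/H]$. Split $[0,1]$ into intervals $I$ of length $\delta\approx H^{-1/2}$. The resulting pieces $v_I$ satisfy the hypothesis of \eqref{cone}. They obey $\|v_I\|_\infty\lc\delta\|g\|_\infty$ and, by Plancherel's theorem, $\sum\|v_I\|_2^2\lc H\|g\|_2^2$. The claim follows.
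\end{proof}

\begin{lemma}\label{model}
Let $g$ be a real function on an interval $\cT\subset[-C,C]$, with $\|g\|_{C^3}\lk1$ and $|g'''|\gk1$. Let $f$ be admissible, with $|\xi_1|\le H^5$ on $\supp\widehat f$. Then
$$S_bf(a)=\int f\big(s,\ a_1+sb_1,\ a_2+sb_2+Hs^2g(b_1)\big)\,ds$$
satisfies $\int_{\cT\times\bbR}\|S_bf\|_4^4\,db\lk K^{-1}\cE(f)$.
\end{lemma}

\begin{proof}
The bound \eqref{fixed} holds for $S_b$, whatever $g$ is. So we may assume that $|\cT|\ge R:=H^{-2/5}$. Let $f_i=\vphi(y_1-i)f$. The functions $S_bf_i$ have boundedly overlapping supports. We treat each $f_i$ separately, after translating it so that it is supported in $\{|y_1|\le1\}$. Note that
\begin{equation}\label{slide}
\int_{\cT\times\bbR}\|S_bf_i\|_4^4\,db\le\int_\cT\frac1R\int_{\substack{b_1\in\cT\\|b_1-t_0|\le R}}\|S_bf_i\|_4^4\,db\,dt_0 .
\end{equation}

Fix $t_0$, and let $c_0+c_1b_1+c_2b_1^2$ be the second order Taylor polynomial of $g$ at $t_0$. By Bernstein's inequality, replacing $g$ with this polynomial changes $S_bf_i$ pointwise by $\lk HR^3\|f\|_\infty$. By \eqref{fixed} with $p=2$, the error in \eqref{slide} is $\lk H^{-2/5}\|f\|_\infty^2\|f_i\|_2^2$. After the replacement, $S_bf_i$ agrees with $\cX_b\tilde f$ up to a translation of $(a_2,b_2)$ depending on $(a_1,b_1)$. Here
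$$\tilde f(s,y)=f_i\big(s,\ y_1,\ y_2+H(c_0s^2+c_1sy_1+c_2y_1^2)\big)$$
is again admissible.

We smoothly remove the frequencies $|\xi_1|\gc H^6$ from $\tilde f$. The $L^4$ norm of the removed part is
$$\lc H^{-6}\|\partial_{y_1}\tilde f\|_4\lk H^{-6}\|\partial_{y_1}f_i\|_4+H^{-5}\|f_i\|_4 .$$
By \eqref{fixed} it contributes $\lk H^{-4}\|f\|_4^4$ after summation in $i$. To the remainder we apply Proposition \ref{dec}, with $\sigma=K^{C_0}/R$ and $j=O(1)$, and then \eqref{fixed}. Apart from the errors just estimated, the integrand on the right of \eqref{slide} is thus
$$\lc\sum_n\|\Delta_{\sigma,n}\tilde f\|_4^4+K^{-1}\|f\|_\infty^2\|f_i\|_2^2 .$$

Since $\int\vphi=1$, we have $\Delta_{\sigma,n}\tilde f=\int_{|\nu-n|\le2}\Delta_{\sigma,n}\Delta_{\sigma,\nu}\tilde f\,d\nu$. So the sum is $\lc\int_\bbR\|\Delta_{\sigma,\nu}\tilde f\|_4^4\,d\nu$. For each fixed $s$, the terms with $c_0$ and $c_1$ only produce a translation and a linear shear, and these do not affect this integral. It therefore equals
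$$\iint\|\Delta_{\sigma,\nu}[f_i(s,\cdot)^h]\|_4^4\,d\nu\,ds,\qquad h=Hg''(t_0)/2 .$$
We have $|dh/dt_0|\gk H$ and $|h|\lk H$. Moreover $\sigma^2/H\le K^{-2C_0}\le K^{-3}$. Integrate in $t_0$, apply Lemma \ref{planar}, and sum in $i$.
\end{proof}

\subsection{\it Families of parabolas}

\begin{lemma}\label{parab}
Let $B\subset\{|b|\le C\}$ be a disc and $I_0\subset[-1,1]$ an interval, both of diameter $\gk1$. Let $G:2B\to\bbR^2$ have derivatives of each order $\lk1$, and suppose that
\begin{equation}\label{third}
|(\partial_{b_1}-\phi\,\partial_{b_2})^3(\phi G_1+G_2)|\gk1\qquad\text{for }b\in2B,\ \phi\in2I_0 .
\end{equation}
Let $\widehat f$ be supported where $\frac12\le\xi_2\le2$ and $\xi_1/\xi_2\in I_0$. Put
$$T^G_bf(a)=\int\vphi(s)f\big(s,\ a+H^5sb+Hs^2G(b)\big)\,ds .$$
Then
$$\int_B\|T_b^Gf\|_2^2\,db\lk H^{-5}\|f\|_2^2,\qquad\int_B\|T^G_bf\|_4^4\,db\lk K^{-1}H^{-5}\cE(f).$$
\end{lemma}

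\begin{proof}
Take the Fourier transform in $a$ and fix $\xi$ and $b_1$. The phase $H^5s\,\xi\cdot b+Hs^2\xi\cdot G(b)$ has mixed derivative $\approx H^5$ in $(b_2,s)$. H\"ormander's theorem \cite{Ho} gives the $L^2$ bound. For the $L^4$ bound put $\sigma=H^{-2}$. We use two observations.

(a) Let $\tilde G$ be measurable, with $|\xi\cdot(\tilde G-G)(b)|\lk\sigma$ for $b\in B$ and all frequencies $\xi$ of $f$. Expanding $e^{iHs^2\xi\cdot(\tilde G-G)}$ in a power series shows that the $L^2$ bound holds for $\tilde G$ too. By Bernstein's inequality, $\|T_b^Gf-T_b^{\tilde G}f\|_\infty\lk H^{-1}\|f\|_\infty$. Hence
$$\int_B\|T^G_bf-T^{\tilde G}_bf\|_4^4\,db\lk H^{-7}\cE(f).$$

(b) Let $\xi_0$ be dual to $s$. For $b^\circ\in\bbR^2$ let $\Pi_{b^\circ}$ have the multiplier $\vphi_0\big((\xi_0+H^5\xi\cdot b^\circ)/(CH^3)\big)$, with $C$ large. It is a convolution with a measure of bounded mass. Suppose that $|\tilde G(b)|\lk1$, and that $|\xi\cdot(b-b^\circ)|\lc\sigma$ for all frequencies $\xi$ of $f$. Then integration by parts in $s$ shows that $T^{\tilde G}_b(f-\Pi_{b^\circ}f)$ is negligible.

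\smallskip
{\it Step 1.} Cover $B$ by a grid of squares $Q$ of side $\sigma$, with centers $b_Q$. By (a) and (b), for $b\in Q$ we may replace $G(b)$ by $G(b_Q)$ and $f$ by $\Pi_{b_Q}f$. The result is $\cX_{H^5b}$ applied to the admissible function
$$\vphi(s)(\Pi_{b_Q}f)(s,\,y+Hs^2G(b_Q)).$$
Apply Proposition \ref{dec} with $\Omega=H^5(Q\cap B)$, $R=H^3$ and $j=O(1)$. Each frequency $(\xi_0,\xi)$ belongs to the supports of $O(H^2)$ of the multipliers of the $\Pi_{b_Q}$. So the error terms add up to
$$H^{-10}K^{-1}H^3\sum_Q\cE(\Pi_{b_Q}f)\lc K^{-1}H^{-5}\cE(f).$$
In the main terms we undo both replacements, using (b) and (a) for $\Delta_{\sigma,n}f$. We obtain
$$\int_B\|T_b^Gf\|_4^4\,db\lk\sum_n\int_B\|T_b^G\Delta_{\sigma,n}f\|_4^4\,db+K^{-1}H^{-5}\cE(f).$$

\smallskip
{\it Step 2.} It remains to prove the $L^4$ bound for $f_n=\Delta_{\sigma,n}f$. Apply the shear $y_2\mapsto y_2+n\sigma y_1$ simultaneously to $y$, $a$, $b$ and $G$. Afterwards $|\xi_1|\lc\sigma$ on $\supp\widehat f_n$, and \eqref{third} reads $|\partial_{b_1}^3G_2|\gk1$.

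Cut the sheared disc by the strips $|b_2-l\sigma|\le\sigma/2$, $l\in\bbZ$. By (a) and (b), on the $l$-th strip we may replace $G(b)$ by $(0,G_2(b_1,l\sigma))$ and $f_n$ by $\Pi_{(0,l\sigma)}f_n$. Dilate $y_1$ by $H^5$, and take $H^5b_2$ as a new variable. Lemma \ref{model} then bounds the contribution of this strip by $K^{-1}H^{-5}\cE(\Pi_{(0,l\sigma)}f_n)$. The supports of these multipliers have bounded overlap, so we can sum in $l$.
\end{proof}

\subsection{\it Changes of variables}
Let $m$ be as in Proposition \ref{nondeg}. Use a partition of unity in $(s,w,\xi)$ at scale $\ka^C$, and expand each piece of the amplitude in a Fourier series. At a cost $\lk1$, this reduces matters to the operator
$$Af(w)=\int f(s,Y(s,w))\,ds,\qquad w\in W,$$
acting on functions with $\supp\widehat f\subset S\times2^k\Xi$. Here $S$, $W$ and $\Xi$ are an interval, a cube and a disc of diameter $O(\ka^C)$, and $|D|,|\cC|\gc\ka$ on a much larger neighborhood of their product. After a rotation and a bounded dilation in $y$, the disc $\Xi$ is centered at $(0,1)$.

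Let $r=H^{-4}$, $s_l=lr$ and $f_l=\vphi(s/r-l)f$. Consider a cube $Q$ of side $r$ with center $w_Q$. By \eqref{loc}, up to a negligible error, $\chi_QAf_l$ has its frequencies in the $O(2^kr)$-neighborhood of $2^k\partial_wY(s_l,w_Q)^\intercal\Xi$. This neighborhood is convex.

Suppose that the doubles of two such sets meet. Taylor expansion gives $\xi,\xi'\in2\Xi$ with
$$(\partial_wY)^\intercal(\xi-\xi')+(s_l-s_{l'})(\partial_w\partial_sY)^\intercal\xi'=O(r+|s_l-s_{l'}|^2).$$
The differential of $w\mapsto(Y,\partial_sY)$ has an inverse of norm $O(1/\ka)$. Hence $|s_l-s_{l'}|\lk r$, and the doubled sets have overlap $\lk1$. Interpolate between orthogonality in $L^2$ and the triangle inequality in $L^\infty$, and sum over $Q$. Up to a negligible error,
\begin{equation}\label{flat}
\|Af\|_{L^4(W)}^4\lk r^{-2}\sum_l\|Af_l\|_{L^4(2W)}^4 .
\end{equation}

Fix $l$, and use $(a,b)=(Y,\partial_sY)(s_l,w)$ as coordinates on $2W$. Cut the $a$-plane into squares of side $r$. On the square with center $a^\circ$, \eqref{ode} gives
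$$Y(s_l+rs,w)=a+rsb+r^2s^2G(a^\circ,b)+O(\ka^{-C}r^3),\qquad|s|\le1.$$
Let $A'f_l$ be obtained from $Af_l$ by dropping the error term. Since $2^kr=H^5$ and $2^kr^2=H$, on this square
$$A'f_l(a,b)=r\,T_b^{G(a^\circ,\cdot)}\tilde f(2^ka),\qquad\tilde f(s,y)=f(s_l+rs,2^{-k}y).$$
Here, with a negligible error, we may restrict $f$ to a cube of side $Cr$ about $(s_l,a^\circ)$ and then cut its frequencies smoothly to $2^k(2\Xi)$. These cubes have bounded overlap. Condition \eqref{third} follows from $|\cC|\gc\ka$ and \eqref{Cdef}. Rescaling Lemma \ref{parab} and summing, we obtain
$$\sum_l\|A'f_l\|_2^2\lk2^{-k}\|f\|_2^2,\qquad\sum_l\|A'f_l\|_4^4\lk K^{-1}r^22^{-k}\cE(f).$$

By Lemma \ref{L2lem}(i), the first bound holds for $Af_l$ as well. By Bernstein's inequality,
$$\|Af_l-A'f_l\|_\infty\lk r\cdot2^kr^3\|f\|_\infty=rH^{-3}\|f\|_\infty .$$
Hence the second bound also holds for $Af_l$. Now \eqref{flat} gives $\|Af\|_{L^4(W)}^4\lk K^{-1}2^{-k}\cE(f)$. \qed

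\section{Proof of Proposition \ref{L4}}\label{generalsect}

We first put the hypothesis into a quantitative form. For $e\in\bbR^2\setminus\{0\}$ let $\alpha(\theta)=\Ga(\theta)\wedge e$ and
$$\cR(\theta,e)=3\ga''(\alpha'^2-\alpha\alpha'')+\ga'''\alpha\alpha' .$$
We claim that $\cR(\cdot,e)$ does not vanish to infinite order at any $\theta_0\in\supp\chi$.

If $\alpha'(\theta_0)=0$, then $\alpha''(\theta_0)\ne0$. In this case $\cR(\theta_0,e)\neq0$ when $\alpha(\theta_0)\neq0$, and $\cR$ has a zero of order two when $\alpha(\theta_0)=0$.

If $\alpha'(\theta_0)\ne0$, choose unimodular linear coordinates in which the curve is a graph $(z,h(z))$ with $z=\alpha(\theta)$. Then $h''=\ga''/\alpha'^3$, which gives $(zh)'''=\cR/\alpha'^5$. Suppose that this vanishes to infinite order. Then $zh$ agrees to infinite order with a quadratic polynomial $c_0+c_1z+c_2z^2$. Since $h''\neq0$ we have $c_0\neq0$, and so $z\ne0$ at the point in question. Thus $\Ga$ has contact of infinite order with the hyperbola $h=c_0/z+c_1+c_2z$. Its asymptote $z=0$ contains the point $\Ga=0$, which is the pole. This contradicts the hypothesis.

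By compactness there is $d\ge1$ with $\sum_{j\le d}|\partial_\theta^j\cR|\gc|e|^2$ near $\supp\chi$. Consequently
\begin{equation}\label{sublevel}
|\{\theta\in\supp\chi:|\cR(\theta,e)|\le\delta\}|\lc\delta^{1/d}\qquad\text{for }|e|\gc1 .
\end{equation}
This is the only way in which the hypothesis is used. For the unit circle and $\la=0$ one finds $\cR(0,e)=-3|e|^2$. By rotation invariance, this proves the stability under $C^3$ perturbations stated in the introduction.

\subsection{\it Decomposition of the symbol}
Let $r=2^{-\eta k}$ and put
$$\eps=r^N,\qquad\eps'=r^{8N},\qquad r'=r^{40N}.$$
The integer $N$ will depend only on $d$, and $\eta$ will then be taken small. We may assume that $r$ is smaller than any fixed power of $\ka$. All the symbols below satisfy \eqref{mild}. On $\supp m$ we have $\ka\lc|E|\lc1$.

Let $|D(\theta_0)|\ge\ka/2$. By \eqref{Cdef},
$$\cC(\theta_0,E)=-6V\prod_{i=1}^4\big(E_1-\zeta_i\,\Ga'(\theta_0)\wedge E\big),$$
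with $|V|\gc\ka$ and with complex roots $\zeta_i=O(1/\ka)$. Let $e^i=(0,1)+(\operatorname{Re}\zeta_i)\Ga'(\theta_0)$. Then $\Ga'(\theta_0)\wedge e^i=1$, and the real part of the $i$-th factor is $E\wedge e^i$. Define
$$n_{\theta_0,\eps}=\prod_{i:\,|\operatorname{Im}\zeta_i|\le\eps}\big(1-\vphi_0(E\wedge e^i/\eps)\big).$$
A factor of $\cC$ with $|\operatorname{Im}\zeta_i|>\eps$ has modulus $\gk\eps$. Therefore, on $\supp m$,
\begin{equation}\label{dich}
\begin{aligned}
|\cC(\theta_0,E)|&\gk\eps^4&&\text{where }n_{\theta_0,\eps}\ne0,\\
|\cC(\theta_0,E)|&\lk\eps&&\text{where }n_{\theta_0,\eps}\ne1 .
\end{aligned}
\end{equation}
Since $E$ is linear in $\xi$, each cutoff is the Fourier transform in $\xi$ of a measure of bounded mass. So the cutoffs do not affect the $L^\infty$ bounds.

With sums over those $l$ that matter on $\supp m$, set
$$n=\sum_l\vphi(\theta/r-l)\,n_{lr,\eps},\qquad n'=\sum_l\vphi(\theta/r'-l)\,n_{lr',\eps'},$$
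and split
$$m=mnn'+mn(1-n')+m(1-n).$$

On the support of the first term, \eqref{dich} gives $|\cC(\theta,E)|\gk\eps'^4$, because $r'=\eps'^5$. Proposition \ref{nondeg} applies with $r'$ in place of $\ka$. It gives the bound $r^{-CN}2^{-k(1+c)}\cE(f)$, which suffices when $\eta$ is small.

\subsection{\it The second term}
On the support of $mn(1-n')$ we have $|\cC(\theta,E)|\lk r^{8N}$. As $\cC=-6V\xi_1^4+O(|\xi_2|)$, this forces $|\xi_2|\gk1$.

Fix a unit vector $e$. Let $\Theta_e$ be the set of $\theta$ that occur in this support with $E$ parallel to $e$. Then $|\cC(\theta,e)|\lk r^{8N}$ on $\Theta_e$. Moreover $\Theta_e$ is covered by those intervals $|\theta-lr|\le r$ for which $|\cC(lr,e)|\gk r^{4N}$. On such an interval, $\cC(\cdot,e)$ differs by $O(r^{8N})$ from a polynomial of degree $8N$. By the Remez inequality, $\Theta_e$ occupies a proportion $\lk(r^{8N}/r^{4N})^{1/(8N)}=r^{1/2}$ of the interval.

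Thus $|\Theta_e|\lk r^{1/2}$. Lemma \ref{L2lem}(ii) and the $L^\infty$ bound give
$$\|A_k[mn(1-n')]f\|_4^4\lk r^{1/2}2^{-k}\cE(f).$$

\subsection{\it The third term}
By telescoping, $m(1-n)$ is a sum of $O(1/r)$ symbols. Each is supported where $|\theta-lr|\le r$ and $|E\wedge e|\le2\eps$, for one of the vectors $e=e^i$ attached to $\theta_0=lr$. On this set $\alpha'\approx1$.

Multiply each of these symbols by $\vphi_0(\cR(\theta,e)/r^{2d})$. By \eqref{sublevel}, the sum of the products is supported on a set of $\theta$ of measure $O(r)$. The corresponding operator has norm $\lk r$ on $L^\infty$. By Lemma \ref{L2lem}(i) it contributes $\lk r^22^{-k}\cE(f)$.

Cut what remains into $O(r^{-2d-1})$ symbols $\tilde m$, each supported over an interval on which $|\cR(\theta,e)|\gc r^{2d}$. By \eqref{Edef}, on $\supp\tilde m$,
$$\vs=\tfrac12t\xi_2\,\alpha/\alpha'+O(\eps).$$
In particular $|\xi_2|\gk1$. By \eqref{freq},
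$$(\xi\cdot X_2Y,\,-\xi\cdot X_1Y,\,\xi\cdot\partial_3Y)=\xi_2\big(\tfrac t2Z(\theta),1\big)+O(\eps),\qquad Z=\Ga+\frac\alpha{\alpha'}\Ga' .$$
Differentiation gives $Z'\wedge Z''=2\cR/\alpha'^2$.

Let $Q$ be a cube of side $\eps$, and let $I$ run over intervals in $s$ of length $\delta=\eps^{1/2}$. Freeze $t$ and the vector fields at the center of $Q$. By \eqref{loc} we may then apply \eqref{cone} to $v_I=\chi_QA_k[\tilde m](\one_If)$, up to negligible errors and with a loss of a power of $1/r$. We have $\|v_I\|_\infty\lk\delta\|f\|_\infty$. Summing over $Q$ and using Lemma \ref{L2lem}(i), we find
$$\|A_k[\tilde m]f\|_4^4\lc r^{-C}\eps^{1/3}2^{-k}\cE(f),$$
where $C$ depends on $d$ but not on $N$. For large $N$, the sum over all $\tilde m$ contributes $O(r2^{-k}\cE(f))$. \qed

\section{Estimates for the global maximal operator}\label{globalsect}

Let $2<p<\infty$ and $M_\circ f=\sup_{1\le t\le2}|f*\mu_t|$. Let $B$ be the unit ball.

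Suppose that $F$ has Euclidean frequencies $|(\xi_0,\xi)|\approx2^j$. In \eqref{conv}, the part with $|\xi|\lc2^{j/2}$ is $O(2^{-jN}\|F\|_p)$, by integration by parts in $s$. The rest is a sum of terms $A_k[m]F$ with $k\ge j/2$. Corollary \ref{cor} gives
\begin{equation}\label{localmax}
\|M_\circ F\|_{L^p(B)}\lc2^{-cj}\|F\|_p
\end{equation}
for some $c\in(0,1)$.

Let $\cL=-X_1^2-X_2^2$, and suppose now that $F=4^{-k}\cL h$. The values of $M_\circ F$ on $B$ depend only on $\chi_0F$, for a suitable cutoff function $\chi_0$ supported in a larger ball $B^*$. The $j$-th inhomogeneous Littlewood--Paley piece of $\chi_0F$ has $L^p$ norm
$$\lc\min\big(\|F\|_{L^p(B^*)},\ 4^{j-k}\|h\|_{L^p(B^*)}\big).$$
Sum \eqref{localmax} in $j$, and then sum over a covering of $\bbH^1$ by left translates of $B$ with bounded overlap. We obtain
\begin{equation}\label{unit}
\|M_\circ F\|_p\lc2^{-ck}(\|F\|_p+\|h\|_p).
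\end{equation}

Put $\psi(\tau)=\vphi_0(\tau)-\vphi_0(4\tau)$ and $\tilde\psi(\tau)=\psi(\tau)/\tau$. By Hulanicki's theorem \cite{Hu}, the operators $\vphi_0(\cL)$, $\psi(\cL)$ and $\tilde\psi(\cL)$ are right convolutions with Schwartz functions. Interpolation between the spectral theorem and $L^\infty$ gives
\begin{equation}\label{LP}
\sum_{l\in\bbZ}\big(\|\psi(4^{-l}\cL)f\|_p^p+\|\tilde\psi(4^{-l}\cL)f\|_p^p\big)\lc\|f\|_p^p .
\end{equation}
For $2^{-l}\le t\le2^{1-l}$ write
$$f=\vphi_0(4^{-l}\cL)f+\sum_{k\ge1}\psi(4^{-k-l}\cL)f .$$
The convolution of the first term with $\mu_t$ is dominated, uniformly in $l$, by the Hardy--Littlewood maximal function of $f$ on $\bbH^1$. For fixed $k$, bound the supremum over $l$ by the $\ell^p$ norm, and use the dilates of \eqref{unit} together with \eqref{LP}. The result is $O(2^{-ck}\|f\|_p)$. Summing in $k$ proves Theorem \ref{main}. For its last sentence, note that a closed analytic curve having contact of infinite order with a hyperbola would be contained in it, which is impossible. \qed

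\section{Critical hyperbolas}\label{hypsect}

In suitable linear coordinates an arc of $\cH$ is given by $\ga(\theta)=2c_0/\theta+2c_1$, with $c_0\neq0$. Then
$$Y_2=x_3+(x_2+c_1t)(s-x_1)+c_0t^2$$
is an affine function of $s$, and
$$\cD Y_2=t\big(2c_0+c_1P_1+(c_1-P_2)\theta\big).$$
The origin of $\bbV_\la$ corresponds to the point $\Ga=P$, and $D=4c_0/\theta+2c_1$. It follows that $\cD Y_2$ vanishes identically if and only if $\cH$ is exceptional.

\subsection*{\it Proof of Theorem \ref{hyp}(i)}
Let $\ell(x,t)$ be the affine function $Y_2(\cdot,w)$, where $w=(x\cdot\exp(-tX_P),t)$. Then $\ell$ is a submersion into the two dimensional space of affine functions. The affine function $\dot\ell=\partial_t\ell$ is nonzero, and its slope $c_1-P_2$ does not depend on $(x,t)$. Choose an interval $S$ and a small box $W$ of parameters $(x,t)$ such that $\chi(\theta)\gc1$ and $|\dot\ell(s)|\gc1$ on $S\times W$. Let $\ell^\circ$ be the value of $\ell$ at the center of $W$.

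We use Schoenberg's version of the Besicovitch construction, as presented by Keich \cite{Ke}. Let $s_1,\dots,s_N$ be equally spaced throughout $S$, listed in that monotone order in which $|\dot\ell(s_j)|$ is nonincreasing. For $\iota\in\{0,1\}^N$ put
$$\ell_\iota(s)=\sum_{j=1}^N\iota_j2^{-j}(s-s_j).$$
Let $\delta=4^{-N}$. Let $F$ be the set of $(s,y_2)\in S\times\bbR$ such that $|y_2-\ell^\circ(s)-\delta\ell_\iota(s)|\le\delta2^{-N}$ for some $\iota$.

If $|s-s_j|\lc1/N$, the terms of $\ell_\iota(s)$ with index greater than $j$ add up to $O(2^{-j}/N)$. So the section of $F$ over $s$ has measure $O(\delta/N+\delta2^{j-N})$. Hence $|F|\lc\delta/N$.

The Wronskian $g\mapsto g'\dot\ell-g\dot\ell'$ is a linear functional on affine functions. It annihilates $\dot\ell$, and it takes the value $\dot\ell(s_j)$ at $s-s_j$. By the choice of order, its values at distinct $\ell_\iota$ differ by $\gc2^{-N}$. Thus the $\ell_\iota$ are $\gc2^{-N}$ separated modulo $\bbR\dot\ell$, at every point of $W$.

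Let $\Omega$ be the set of $(x,t)\in W$ such that $\ell(x,t)$ is within $c\delta2^{-N}$ of some $\ell^\circ+\delta\ell_\iota$, where $c$ is small. Then $|\Omega|\gc\delta^22^{-N}$. For fixed $x$, the section of $\Omega$ lies in an interval of length $O(\delta)$. On this interval $\ell(x,\cdot)$ is affine in $t$ up to $O(\delta^2)$. By the separation only one $\iota$ occurs, so the section has measure $O(\delta2^{-N})$. Consequently the projection of $\Omega$ to $x$-space has measure $\gc\delta$.

For $f=\one_F(s,y_2)\one_{[-C,C]}(y_1)$ we have $Mf\gc1$ on this projection, while $\|f\|_p^p\lc\delta/N$. So the norm of $M$ on $L^p$ is $\gc N^{1/p}$ for all large $N$. \qed

\subsection*{\it Proof of Theorem \ref{hyp}(ii)}
Now $c_1\ne0$ and $\xi\cdot\cD Y=\xi_1\cD Y_1$. It suffices to establish the conclusion of Corollary \ref{cor}. In its proof, split $m''$ further by the cutoff $\vphi_0(\xi_1/\ka_1)$, where $\ka_1$ is a large power of $\ka$.

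For the part with $|\xi_1|\le2\ka_1$, Lemma \ref{L2lem}(i) and \eqref{sob} bound the maximal operator on $L^2$ by $O(\ka^{-C}\ka_1^{1/2})$. This decays exponentially in $k$, and we interpolate with $L^\infty$.

The other part is of class $\ka_1$, and $|E_1|\ge\ka_1$ on its support. So only vectors $e$ with $|e_1|\gc\ka_1$ occur in the third term in \S\ref{generalsect}. A calculation gives
$$\cR(\theta,e)=6\ga''\theta^{-3}e_1\big(c_1e_2\theta^2+4c_0e_2\theta-2c_0c_1e_1\big).$$
For these $e$, therefore, \eqref{sublevel} holds with $d=2$ and an extra factor $\ka_1^{-1/2}$. The proof in \S\ref{generalsect} gives \eqref{L4eq} with $\ka_1$ in place of $\ka$. This suffices when $\eta$ is small. \qed

\appendix
\section{\it $L^2$ estimates}

Related space-time $L^2$ estimates appear in \cite{RSS,Kim}. We need versions that allow rough cutoffs and zeros of $D$.

Replace $x_3$ by $x_3+x_1x_2$, put $\omega=\xi_1+s\xi_2$, and use Plancherel's theorem in $(x_2,x_3)$. The $L^2$ norm of $A_k[m]$ is then controlled by the supremum over $(\omega,\xi_2)$ of the norms of the operators
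$$Th(x_1,t)=\int e^{i2^k\Phi}\,m(\theta,t,\omega-s\xi_2,\xi_2)\,h(s)\,ds,$$
where $\Phi=\vs\,t\ga(\theta)$ and $\vs=\omega-\frac12\xi_2(s+x_1)$. We have
\begin{equation}\label{Phi}
\Phi_s=E_2,\qquad\Phi_{sx_1}=-\vs\ga''/t,\qquad\Phi_{st}=\theta\,\Phi_{sx_1}-\tfrac12\xi_2D .
\end{equation}
Thus $|\nabla_{x_1,t}\Phi_s|\approx|\vs|+|\xi_2D|$. Note also that $|\vs|+|\xi_2|\approx1$.

\begin{lemma}\label{L2lem}
Let $m$ satisfy \eqref{mild}, and let $|D|\ge\ka\ge2^{-k/100}$ on $\supp m$.

(i) We have $\|A_k[m]f\|_2^2\lk2^{-k}\|f\|_2^2$.

(ii) Suppose also that $|\xi_2|\gk1$ on $\supp m$, and let $\delta\ge2^{-k}$. Suppose that for every $e\neq0$ the set of $\theta$ occurring in $\supp m$ with $E$ parallel to $e$ has measure at most $\delta$. Then $\|A_k[m]f\|_2^2\lk\delta2^{-k}\|f\|_2^2$.
\end{lemma}

\begin{proof}
At a cost $\lk1$ we localize $(x_1,t,s)$ to a cube of side $c\ka$ on which $|\Phi_{sx_1}|\gc\ka$ or $|\Phi_{st}|\gc\ka$. Integration by parts shows that the kernel of $T^*T$ is $O(2^{-kN})$ for $|s-s'|\ge2^{-9k/10}$. So we may assume that $h$ is supported within $2^{-9k/10}$ of a point $s_0$. By Taylor expansion,
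$$|Th(x_1,t)|\le|m|\,|\widehat h(-2^k\Phi_s)|+O(2^{-4k/5}\|h\|_1),$$
with $m$ and $\Phi_s$ evaluated at $s=s_0$. The error is $O(2^{-5k/4}\|h\|_2)$. Using $\Phi_s$ as one of the variables of integration gives (i).

For (ii), note that $\xi$ is now fixed. In the variables $(\theta,t)$ we have $|\partial_tE_2|=|\xi_2D|/2\gk1$. So we can integrate in $(\theta,E_2)$. Since $E_1=\xi_1$, fixing $E_2$ fixes $E$, and then $\theta$ ranges over a set of measure at most $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{L2}]
Where $|\vs|+|D|\gc1$, H\"ormander's theorem \cite{Ho} gives $\|T\|\lc2^{-k/2}$. It is applied locally in $(x_1,s)$ or in $(t,s)$. By \eqref{sob} this part of the maximal operator has norm $O(1)$.

It remains to consider a small neighborhood of $\{\vs=0,\ \theta=\theta_0\}$, where $D(\theta_0)=0$. There $|\xi_2|\approx1$. Decompose dyadically into $O(k)$ pieces on which $|\vs|+|\theta-\theta_0|\approx\rho>2^{-k/3}$, and a last piece on which this quantity is $\lc\rho=2^{-k/3}$. We show that each piece contributes $O(1)$. For the last piece the trivial bound replaces H\"ormander's theorem in what follows.

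Suppose that $\theta_0\neq0$, so that $|D|\approx|\theta-\theta_0|$. The kernel of $T$ is supported within $O(\rho)$ of the line
$$s+x_1=2\omega/\xi_2,\qquad s-x_1=t\theta_0 .$$
Cover the support by cubes of side $c\rho$. Their projections to the $s$-axis have bounded overlap, and so do their projections to the $(x_1,t)$-plane. It is therefore enough to treat one cube. Rescale it to unit size, and discard the terms of the phase that depend only on $s$ or only on $(x_1,t)$. By \eqref{Phi} the phase becomes $2^k\rho^3\tilde\Phi$, where $\tilde\Phi$ has bounded derivatives and $|\nabla_{x_1,t}\tilde\Phi_s|\approx1$. Hence
$$\|T\|\lc\rho^{3/2}(2^k\rho^3)^{-1/2}=2^{-k/2}.$$
Applying $\cD$ costs a factor $O(2^k)$, and \eqref{sob} gives the claim.

Suppose that $\theta_0=0$, so that $\ga(0)=0$ and $|D|\approx\theta^2$. Now $x_1$ and $s$ both lie within $O(\rho)$ of $\omega/\xi_2$. We rescale these two variables by $\rho$ and leave $t$ alone. The linear part of $\ga$ contributes to $\Phi$ a function of $s$ plus a function of $x_1$, which we discard. The rest is $\rho^3\tilde\Phi$, where $\tilde\Phi$ has bounded derivatives. By \eqref{Phi},
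$$|\nabla_{x_1,t}\tilde\Phi_s|\approx\rho^{-1}|\Phi_{sx_1}|+\rho^{-2}|\Phi_{st}|\gc1 .$$
Hence $\|T\|\lc\rho(2^k\rho^3)^{-1/2}=(2^k\rho)^{-1/2}$. In this case \eqref{freq} shows that $\xi\cdot\cD Y=O(|\vs|+|\Ga|)=O(\rho)$. So applying $\cD$ costs only a factor $O(2^k\rho+\rho^{-1})=O(2^k\rho)$, and \eqref{sob} again gives the claim.
\end{proof}

\end{document}
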